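\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\W}{\mathcal W}
\newcommand{\PP}{\mathcal P}
\newcommand{\T}{\mathcal T}
\newcommand{\V}{\mathcal V}
\newcommand{\G}{\mathcal G}
\newcommand{\RR}{\mathcal R}
\newcommand{\M}{\mathcal M}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title{\bf Uniqueness for the inverse problem of isotropic elasticity
with local data and piecewise smooth Lam\'e parameters}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\footnotesize\textbf{Abstract.} We prove that static measurements
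of displacement and traction on an arbitrarily small smooth portion of the
boundary of an isotropic elastic body determine both Lam\'e parameters in the
whole body, in every dimension $n\ge2$. The parameters are piecewise smooth
and the interfaces across which they jump are unknown. No smallness,
monotonicity or analyticity is assumed.}

\section{Introduction}

This paper concerns the uniqueness issue for the inverse boundary value
problem of isotropic elasticity, when only part of the boundary is accessible.
We first formulate the problem.

The displacement $u$ of an isotropic elastic body $\Omega\subset\R^n$, in
equilibrium and free of body forces, solves the Lam\'e system
\begin{equation}\label{lame}
Lu=\dv(\CC\nabla u)=0\quad\text{in }\Omega,\qquad
\CC A=\lambda(\operatorname{tr}A)I+\mu(A+A^T).
\end{equation}
Given an open portion $\Sigma$ of $\partial\Omega$, the local
Dirichlet-to-Neumann (D-N) map $\Lambda^\Sigma_{\CC}$ sends a boundary
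displacement supported in $\Sigma$ to the traction that it produces on
$\Sigma$. One asks whether $\Lambda^\Sigma_\CC$ determines the functions
$\lambda$ and $\mu$. This is the elastic counterpart of Calder\'on's problem
\cite{C}.

For measurements on all of $\partial\Omega$, the linearized problem was solved
by Ikehata \cite{Ik}, and Nakamura and Uhlmann \cite{NU2} recovered the Taylor
series of $\lambda,\mu$ at the boundary. Interior uniqueness in dimension
three was proved in \cite{NU1} and \cite{ER} for $\mu$ close to a constant.
Imanuvilov and Yamamoto \cite{IY} treated the plane with no smallness
condition, and the recent preprint \cite{O2} removes that condition for smooth
parameters in $\R^3$, again with full data.

Less is known for partial data. The result of \cite{IUY} requires $\mu$ to be
constant and restricts the measurement sets. Piecewise constant tensors are
determined in \cite{BFV}, \cite{BFMRV} and \cite{CHN}, and an inclusion in a
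known background in \cite{ADMR}, \cite{MR} and \cite{FMRS}. For scalar
equations there has been much progress this year. Uhlmann and Wang \cite{UW}
determine a potential near the measured portion, and the preprint \cite{O1}
determines a smooth Riemannian metric from any boundary patch; see also
\cite{CO} and \cite{CLLT}. To our knowledge, the local data problem for the
Lam\'e system has remained open even for smooth parameters.

We solve it here in every dimension $n\ge 2$, and we allow the parameters to
jump across unknown interfaces (Theorem \ref{main}). The case of smooth
parameters with $n=3$ and $\Sigma=\partial\Omega$ is the theorem of \cite{O2}.
Our result is qualitative: we prove no stability estimate.

We start from the method by which Gaburro and Sincich \cite{GS}, following
Alessandrini and Vessella \cite{AV} and Isakov \cite{Is}, treat a conductivity
that is a piecewise constant multiple of a known matrix. From the Green's
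functions of two media one builds a function $S(y,z)$ which solves the first
equation in $y$ and the second in $z$. Unique continuation in each variable
carries the data through the region where the media are known to agree. The
asymptotics of $S$ at the edge of that region then identify the next piece.
In our setting such asymptotics give only a Taylor series, which does not
determine a smooth function. We therefore push the continuation in the two
variables \emph{past} the edge. This produces a map from solutions of the first
system to solutions of the second, whose value at a point depends only on a
small ball around that point. A Carleman estimate for the multipole expansion
of this map shows that it is a differential operator. Since it fixes the rigid
motions, it turns out to be the identity.

Several ideas are borrowed. Continuing a mixed Green kernel and reading it as a
transfer of solutions on small balls is, as far as we recall, also the plan of
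\cite{O1} in the scalar case. We claim no priority for that plan, and we use no
result of \cite{O1} or \cite{O2}. Theorem \ref{asym} is a version at an
interface of the boundary determination of \cite{KV} and \cite{NU2}. The
reductions in Lemma \ref{red} are of the kind used in \cite{AITY} and
\cite{ER}. The spectral splitting in Lemma \ref{balls} comes from the theory of
separately analytic functions \cite{Z}. Identity \eqref{pestov} is a flat,
weighted relative of the energy identities of tensor tomography \cite{PSU}.

Section 2 contains the assumptions and the main theorem. In Section 3 we deduce
it from two results: Theorem \ref{asym}, on the asymptotics at an interface,
and Theorem \ref{ucp}, on unique continuation of the parameters. These are
proved in Section 4.

\section{Main Result}

\subsection{Notation and definitions}

We write $x=(x',x_n)$. The open ball of centre $x$ and radius $r$ is $B_r(x)$,
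and $B_r=B_r(0)$. The norm of $L^2(E)$ is $\|\cdot\|_E$, the symmetric part of
$\nabla u$ is $\widehat\nabla u$, and smooth means $C^\infty$.

\begin{definition}
A tensor $\CC$ as in \eqref{lame} is \emph{admissible} if $\lambda,\mu$ are
bounded and measurable and, for some $\alpha>0$,
\[
\mu\ge\alpha,\qquad n\lambda+2\mu\ge\alpha\qquad\text{almost everywhere.}
\]
\end{definition}

In this case $\lambda+\mu$ is positive, and the energy form is coercive on
$H^1_0$ by Korn's inequality.

\begin{definition}
A \emph{chart} at $x$ is a neighbourhood $N$ of $x$ together with a smooth
diffeomorphism of $\overline N$ onto $\overline B_1$ sending $x$ to $0$. The
preimages of $B_1\cap\{\pm x_n>0\}$ and $B_1\cap\{x_n=0\}$ are denoted by
$N^\pm$ and $\Gamma$. The chart is \emph{adapted} to $\CC$ if, on each of
$N^\pm$, the parameters agree almost everywhere with functions in
$C^\infty(\overline{N^\pm})$. A point is \emph{regular} for $\CC$ if there is
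an adapted chart at it.
\end{definition}

\begin{definition}
Let $H^{1/2}_{co}(\Sigma)$ consist of the elements of
$H^{1/2}(\partial\Omega;\R^n)$ with support in $\Sigma$. For
$f,g\in H^{1/2}_{co}(\Sigma)$ the \emph{local D-N map} is given by
\[
\langle\Lambda^\Sigma_\CC f,g\rangle=\int_\Omega\CC\nabla u:\nabla v,
\]
where $u\in H^1(\Omega)$ solves \eqref{lame} with trace $f$, and
$v\in H^1(\Omega)$ has trace $g$.
\end{definition}

\subsection{Our assumptions}

\subsubsection{Assumptions about the domain $\Omega$}

\begin{enumerate}
\item $\Omega\subset\R^n$, $n\ge2$, is a bounded connected open set with
Lipschitz boundary.
\item $\Sigma$ is a non-empty open portion of $\partial\Omega$ of class
$C^\infty$.
\end{enumerate}

\subsubsection{A-priori information on the Lam\'e parameters: the class
$\mathcal C$}

\begin{definition}
An admissible tensor $\CC$ on $\Omega$ belongs to $\mathcal C$ if
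\begin{enumerate}
\item the points of $\Omega$ which are not regular for $\CC$ form a set of zero
$(n-1)$-dimensional Hausdorff measure;
\item $\lambda$ and $\mu$ are smooth up to the boundary near every point of a
dense open subset of $\Sigma$.
\end{enumerate}
\end{definition}

Thus $\mathcal C$ contains the admissible tensors that are smooth on
$\overline\Omega$. It also contains those that are smooth on the closure of
each cell of a finite partition, such as a polyhedral one or one made of nested
smooth inclusions. Edges and junctions are allowed, and the partition is not
given.

\begin{theorem}\label{main}
Let $\Omega$ and $\Sigma$ be as above, and let $\CC_1,\CC_2\in\mathcal C$ have
Lam\'e parameters $(\lambda_1,\mu_1)$ and $(\lambda_2,\mu_2)$. If
$\Lambda^\Sigma_{\CC_1}=\Lambda^\Sigma_{\CC_2}$, then
\[
\lambda_1=\lambda_2\quad\text{and}\quad\mu_1=\mu_2
\qquad\text{almost everywhere in }\Omega.
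\]
\end{theorem}

\section{Proof of the main result}

We shall use the following consequence of the three spheres inequality for the
Lam\'e system \cite{AM}, obtained by iterating it along chains of balls. Let
$\CC$ be admissible and smooth in a connected open set $O$, let
$\omega\subset O$ be a ball and let $E\subset O$ be compact. Then there are $C$
and $\vartheta\in(0,1)$ such that
\begin{equation}\label{small}
\|u\|_E\le C\|u\|_\omega^\vartheta\|u\|_O^{1-\vartheta}
\qquad\text{whenever }u\in L^2(O)\text{ and }Lu=0\text{ in }O.
\end{equation}
In particular, solutions have the unique continuation property in $O$.

\subsection{Measurable parameters}

\subsubsection{Green's operators}

Let $\CC_1,\CC_2$ be admissible on a bounded open set $\Omega_0$, with
operators $L_1,L_2$. Let $G_i:H^{-1}(\Omega_0)\to H^1_0(\Omega_0)$ be the
inverse of $-L_i$. It is symmetric:
$\langle F,G_iF'\rangle=\langle F',G_iF\rangle$.

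\subsubsection{Integral solutions}

The integral solution of \cite{AV} and \cite{GS}, with its two poles replaced
by sources $F,F'$, is
\begin{equation}\label{S}
S(F,F')=\int_{\Omega_0}(\CC_1-\CC_2)\nabla G_1F:\nabla G_2F'
=\langle F,G_2F'-G_1F'\rangle .
\end{equation}

\begin{definition}
The tensors are \emph{matched} on an open set $\W\subset\Omega_0$ if
$\CC_1=\CC_2$ in $\W$ and $S(F,F')=0$ for all $F,F'\in C_c^\infty(\W)$.
\end{definition}

Let $\mathcal F(\W)$ be the space of those $F\in H^{-1}(\Omega_0)$ which
annihilate every $\phi\in H^1_0(\Omega_0)$ vanishing in $\W$.

\begin{lemma}\label{match}
Let the tensors be matched on $\W$.
\begin{enumerate}
\item[(a)] If $F,F'\in\mathcal F(\W)$, then $G_1F=G_2F$ in $\W$ and
$S(F,F')=0$.
\item[(b)] If $\mathbb E$ vanishes outside $\W$ and both tensors
$\CC_i+\mathbb E$ are admissible, then they are matched on $\W$.
\item[(c)] If $\CC_1$ and $\CC_2$ are equal and smooth in a connected open set
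$\W'$ which meets $\W$, then they are matched on $\W'$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) By the Hahn--Banach theorem $C_c^\infty(\W)$ is dense in $\mathcal F(\W)$.
Now use \eqref{S}.

(b) Let $\widetilde G_i$ be the new Green's operators, $F\in C_c^\infty(\W)$
and $u=\widetilde G_1F$. Then $u=G_1F'$ with
$F'=F+\dv(\mathbb E\nabla u)\in\mathcal F(\W)$. By (a), $v=G_2F'$ equals $u$ in
$\W$. Hence $\mathbb E\nabla v=\mathbb E\nabla u$, which gives
$v=\widetilde G_2F$.

(c) For every $F$, the function $(G_1-G_2)F$ solves the common homogeneous
system in $\W'$. If $F\in C_c^\infty(\W\cap\W')$, it vanishes in $\W\cap\W'$
and so in $\W'$. By symmetry, for $F'\in C_c^\infty(\W')$ the function
$(G_1-G_2)F'$ vanishes in $\W\cap\W'$, and so in $\W'$.
\end{proof}

\subsection{Piecewise smooth parameters}

In the next two statements the tensors are only assumed to be admissible
outside the sets that are mentioned.

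\begin{theorem}[{\bf Asymptotics at an interface}]\label{asym}
Let $N\subset\Omega_0$ be a chart adapted to both tensors. If they are matched
on $N^-$, then the restrictions of $\lambda_1-\lambda_2$ and $\mu_1-\mu_2$ to
$N^+$ vanish to infinite order on $\Gamma$.
\end{theorem}

\begin{theorem}[{\bf Unique continuation of the parameters}]\label{ucp}
Let both tensors be smooth in a connected open set
$\mathcal U\subset\Omega_0$. If they are matched on some ball in $\mathcal U$,
then they are matched on $\mathcal U$.
\end{theorem}

\subsection{Proof of Theorem \ref{main}}

\emph{Step 1: crossing an interface.} Let $N$ be a chart at $x$ adapted to both
tensors, and suppose that they are matched on some ball in $N$. We claim that
they are matched near $x$.

By Theorem \ref{ucp} they are matched on one side, say $N^-$. Extend
$\CC_1|_{N^+}$ smoothly across $\Gamma$. The extension is admissible in a
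smaller chart $N_0$ at $x$, obtained by restricting the same diffeomorphism.
Replace both tensors in $N_0^-$ by this extension. The new tensors are smooth
in $N_0$ by Theorem \ref{asym}, and matched on $N^-$ by Lemma \ref{match}(b).
By Theorem \ref{ucp} they are matched on $N_0$. Lemma \ref{match}(b), now with
$\W=N_0$, allows us to undo the replacement.

\emph{Step 2: entering $\Omega$.} Choose $P\in\Sigma$ near which both tensors
are smooth up to the boundary, and a small ball $B$ centred at $P$ with
$\overline B\cap\partial\Omega\subset\Sigma$. Put $\Omega_0=\Omega\cup B$ and
set $\lambda_i=\mu_i=1$ in $D_0=B\setminus\overline\Omega$.

Let $F\in C_c^\infty(D_0)$. The trace of $G_1F$ on $\partial\Omega$ lies in
$H^{1/2}_{co}(\Sigma)$. Replace $G_1F$ in $\Omega$ by the solution of $L_2u=0$
with the same trace. The resulting function lies in $H^1_0(\Omega_0)$ and,
since the local D-N maps agree, it satisfies the weak equation that defines
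$G_2F$. So the tensors are matched on $D_0$. By Step 1 they are matched near
$P$.

\emph{Step 3: exhausting $\Omega$.} Let $R$ be the open set of points of
$\Omega$ which are regular for both tensors. It has full measure. It is
connected, because a relatively closed set of zero $(n-1)$-dimensional measure
does not disconnect a domain. Let $R'\subset R$ be the open set of points at
which a single chart is adapted to both tensors.

Given $x\in R$, take charts $N_1\subset N_2$ at $x$ adapted to $\CC_1$ and
$\CC_2$, with interfaces $\Gamma_1$ and $\Gamma_2$. Every point of $N_1$
outside $\Gamma_1\cap\Gamma_2$ belongs to $R'$. If $\Gamma_1\subset\Gamma_2$,
the two hypersurfaces coincide near $x$, and $x\in R'$. In all cases $R'$
contains $N_1^\pm$ and a neighbourhood of some point of $\Gamma_1$. Hence
$N_1\cap R'$ is connected and has full measure in $N_1$. It follows that $R'$
is connected and has full measure in $\Omega$.

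The points of $R'$ near which the tensors are matched form an open set. It is
non-empty by Step 2 and closed in $R'$ by Step 1. So it is all of $R'$.\qed

\section{Proof of technical propositions}

\subsection{Proof of the asymptotics at an interface}

\begin{proof}[Proof of Theorem \ref{asym}]
We argue by induction. Suppose that, for some $m\ge0$, all derivatives of order
less than $m$ of the two differences vanish on $\Gamma$. Fix a point of
$\Gamma$. After a rigid motion it is the origin, and there are smooth
coordinates $\xi=\Psi(x)$ with $\Psi(0)=0$ and $D\Psi(0)=I$, in which $N^+$ is
locally $\{\xi_n>0\}$. There
\[
\lambda_1-\lambda_2=\xi_n^m(a+O(|\xi|)),\qquad
\mu_1-\mu_2=\xi_n^m(b+O(|\xi|)),
\]
and we must show that $a=b=0$.

Consider the harmonic functions
\[
H(z)=\int_{\R^{n-1}}e^{i\eta\cdot z'-|\eta|z_n}\varrho(\eta)\,d\eta,\qquad
\varrho\in C_c^\infty(\R^{n-1}\setminus\{0\}),
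\]
and let $\mathcal S$ be the span of the products $z_n^kH$, $k\ge0$. Its
elements decrease rapidly in $\{z_n\ge0\}$. It is stable under conjugation,
differentiation and multiplication by polynomials. We have
\[
\Delta(z_n^{k+1}H)=2(k+1)z_n^k\partial_nH+k(k+1)z_n^{k-1}H,
\]
and $\partial_n$ is invertible on the functions $H$. By induction on $k$,
$\Delta\mathcal S=\mathcal S$.

Let $L_i^0$ be the Lam\'e operator with the constant parameters
$\lambda=\lambda_i(0^+)$, $\mu=\mu_i(0^+)$. It maps $\mathcal S^n$ onto itself,
because
\[
L_i^0\big((\lambda+2\mu)\Delta-(\lambda+\mu)\nabla\dv\big)
=\mu(\lambda+2\mu)\Delta^2 .
\]
In the variable $z=\Psi(x)/t$, Taylor's formula expands $t^2L_i$ as
$\sum_kt^kL_i^k$, where the $L_i^k$ have polynomial coefficients. Given a real
$U_i^0\in\mathcal S^n$ with $L_i^0U_i^0=0$, choose real $U_i^k\in\mathcal S^n$
with $L_i^0U_i^k=-\sum_{l=1}^kL_i^lU_i^{k-l}$. Fix $M>m+n$ and a cut-off
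function $\chi$ with small support, equal to $1$ near $0$. Then
\[
v_i(x)=\chi(x)\sum_{k=0}^Mt^kU_i^k(\Psi(x)/t)
\]
satisfies $\|L_iv_i\|_{N^+}=O(t^{M-1})$ and $\|\nabla v_i\|_{N^+}=O(1)$ as
$t\to0$.

Extend $v_i$ in any way to an element of $H^1_0(N)$. Let $r_i$ equal $L_iv_i$
in $N^+$ and zero elsewhere. Integration by parts in $N^+$ shows that
$F_i=r_i-L_iv_i$ belongs to $\mathcal F(N^-)$. Moreover $G_iF_i=v_i+G_ir_i$,
and $G_ir_i=O(t^{M-1})$ in $H^1_0(\Omega_0)$. The integrand in \eqref{S}
vanishes in $N^-$. Hence, by Lemma \ref{match}(a),
\[
0=\lim_{t\to0}t^{2-n-m}S(F_1,F_2)
=\int_{z_n>0}z_n^m\big(a\dv U_1^0\,\dv U_2^0
+2b\,\widehat\nabla U_1^0:\widehat\nabla U_2^0\big)\,dz .
\]
Fix a real $H\ne0$. The choice $U_1^0=U_2^0=\nabla H$ gives $b=0$. Next take,
with the constants of $L_i^0$,
\[
U_i^0=z_n\nabla H-\frac{\lambda+3\mu}{\lambda+\mu}He_n,
\qquad\text{so that}\qquad
\dv U_i^0=-\frac{2\mu}{\lambda+\mu}\partial_nH .
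\]
This solves $L_i^0U_i^0=0$ and gives $a=0$.
\end{proof}

\subsection{Proof of the unique continuation theorem}

\subsubsection{Systems with the Laplacian as principal part}

By a \emph{Laplace system} of size $m$ we mean an operator
\[
\PP=\Delta+\sum_{a=1}^nM_a\partial_a+M_0
\]
with smooth real $m\times m$ matrix coefficients.

\begin{lemma}\label{red}
Where $\CC$ is smooth, there are Laplace systems $\PP^\flat$ and $\PP^\sharp$
of size $n+1$ with the following properties.
\begin{enumerate}
\item[(a)] If $Lu=0$, then $\PP^\flat(u,\dv u)=0$.
\item[(b)] If $\PP^\sharp(w,f)=0$, then $L(w+\nabla f)=0$.
\item[(c)] If $Lu=0$ and
\begin{equation}\label{feq}
\mu\Delta f+2\nabla\mu\cdot\nabla f=-(\lambda+\mu)\dv u,
\end{equation}
then $\PP^\sharp(u-\nabla f,f)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
With $\theta=\dv u$ we have
\begin{align*}
Lu&=\mu\Delta u+(\lambda+\mu)\nabla\theta+\theta\nabla\lambda
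+2\widehat\nabla u\,\nabla\mu,\\
\dv Lu&=\Delta(\lambda\theta)+2\mu\Delta\theta
+2\nabla\mu\cdot(\Delta u+\nabla\theta)+2\widehat\nabla u:\nabla^2\mu .
\end{align*}
Using the first line to eliminate $\Delta u$ from the second proves (a). Next,
$L(w+\nabla f)=\nabla E_0+E$, where
\begin{align*}
E_0&=(\lambda+2\mu)\Delta f+(\lambda+\mu)\dv w+2\nabla\mu\cdot\nabla f,\\
E&=\mu\Delta w-(\dv w+2\Delta f)\nabla\mu+2\widehat\nabla w\,\nabla\mu
-2\nabla^2\mu\,\nabla f .
\end{align*}
After eliminating $\Delta f$ from $E$, the equations $E=0$, $E_0=0$ become a
Laplace system. This proves (b). For $w=u-\nabla f$ the equation $E_0=0$ is
\eqref{feq}, and then $E=Lu=0$. This proves (c).
\end{proof}

For $s\in\mathbb Z+\frac12$ let $Y^s$ be the space with norm
$[V]_s=\||z|^{-s-n/2}V\|_{\R^n}$. Let $X^s$ consist of the
$V\in H^2_{loc}(\R^n\setminus\{0\})$ with $\nabla^kV\in Y^{s-k}$ for
$k=0,1,2$. The next estimate is classical.

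\begin{lemma}\label{log}
There are $\kappa_0,C>0$, depending only on $n$ and $m$, with the following
property. If $|z|\sum_{a\ge1}|M_a|+|z|^2|M_0|\le\kappa_0$ in $\R^n$, then for
every $s\in\mathbb Z+\frac12$ the map $\PP:X^s\to Y^{s-2}$ is an isomorphism
and
\begin{equation}\label{logest}
(1+|s|)[V]_s+[\nabla V]_{s-1}\le C[\PP V]_{s-2}.
\end{equation}
\end{lemma}

\begin{proof}
Expand $|z|^{-s}V$ in spherical harmonics of degree $k$, and take the Fourier
transform in $\log|z|$, with dual variable $\sigma$. Then $|z|^2\Delta$ becomes
multiplication by
\[
(i\sigma+s-k)(i\sigma+s+k+n-2).
\]
Both factors have modulus at least $1/2$, and the larger has modulus at least
$c(n)(1+|s|+|\sigma|+k)$. For fixed $s$ the product is comparable to
$1+\sigma^2+k^2$. This proves the lemma for $\Delta$. The general case follows
by a Neumann series.
\end{proof}

By cutting off the coefficients, we see that \eqref{logest} holds for any
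Laplace system when $V$ is supported in a small enough punctured ball. The
radius does not depend on $s$.

\subsubsection{Transfer of solutions on small balls}\label{transfer}

In this subsection $\omega\subset\W\subset O$ are concentric balls with radii
in the ratio $1:2:4$. Both tensors are smooth near
$\overline O\subset\Omega_0$ and they are matched on $\W$. The origin is a
point of $\partial\W$, at which $\nu$ is the inner unit normal. Sources $F$
range over $L^2(\omega)$.

\begin{lemma}\label{runge}
Let $B$ be a ball with $\overline B\subset O\setminus\overline\omega$. Every
solution of $L_iu=0$ near $\overline B$ is a limit in $L^2(B)$ of functions
$G_iF$.
\end{lemma}

\begin{proof}
Let $g\in L^2(B)$ be orthogonal to every $G_iF$. Then $w=G_ig$ vanishes in
$\omega$, and hence in $O\setminus\overline B$. Therefore
$\int g\cdot u=\int_B\CC_i\nabla w:\nabla u=0$.
\end{proof}

The main feature of the next lemma is that $R'$ may be arbitrarily close
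to $R$.

\begin{lemma}\label{balls}
Let $x\cdot\nu>0$ and $0<R'<R$. For every sufficiently small $h>0$ there is
$C_h$ such that
\[
\|G_2F\|_{B_{R'h}(hx)}\le C_h\|G_1F\|_{B_{Rh}(hx)}\qquad\text{for all }F .
\]
The same holds with the indices $1$ and $2$ interchanged.
\end{lemma}

\begin{proof}
Multiplying $x,R,R'$ by a large constant and dividing $h$ by it, we may assume
that $R'>1$ and that $B_h(hx)\subset\W$ for small $h$. Within this proof all
balls $B_r$, and all annuli $A(r,r')=B_{r'}\setminus\overline B_r$, are centred
at $hx$. Define
\[
\RR:L^2(\omega)\to L^2(B_h),\qquad \RR F=G_1F|_{B_h}=G_2F|_{B_h}.
\]
Its adjoint is $\RR^*g=G_1g|_\omega$. Choose $q<1$ and $\eta>0$ so that
$R_1=R'/q^2$ and $R_2=q^2R$ satisfy $R_1^{1+\eta}<R_2$. Fix $c>0$, independent
of $h$, such that $B_{4c}\subset O\setminus\overline\omega$ and
\eqref{logest} holds in the punctured ball $B_c$ for both systems
$\PP_i^\flat$. Below, $C_h$ may depend on $h$ but not on $s$, $k$, $F$ or $g$.
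The constant $C_0\ge1$ is also independent of $h$.

\emph{Continuation outwards.} Let $v=G_2F$. Apply \eqref{logest} to
$\chi(v,\dv v)$, where $\chi\in C_c^\infty(A(q^2h,c))$ equals $1$ on
$A(qh,c/2)$. Bounding the commutator terms by interior estimates, we get
\begin{equation}\label{out}
\|G_2F\|_{B_{R'h}}\le C_h\big(R_1^s\|\RR F\|+(C_0h)^s\|F\|\big).
\end{equation}
This holds first for positive half-integers $s$ and then, with a larger $C_h$,
for all $s\ge0$.

\emph{Continuation inwards.} Let $g\in L^2(B_h)$ and $w=G_1g$. Apply
\eqref{logest}, with $-s$ in place of $s$, to $\chi(w,\dv w)$, where now
$\chi\in C_c^\infty(A(h,c))$ equals $1$ on $A(h/q,c/2)$. This gives
\[
(qRh)^s\|w\|_{A(qRh,Rh)}+(c/8)^s\|w\|_{A(c/8,c/4)}
\le C_h\big((h/q)^s\|g\|+c^s\|w\|_{A(c/3,2c)}\big).
\]
The Caccioppoli and Korn inequalities give
$\|w\|_{\Omega_0\setminus B_{c/4}}\le C\|w\|_{A(c/8,c/4)}$. So \eqref{small}
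yields
\[
\|w\|_{A(c/3,2c)}\le C\|w\|_\omega^\vartheta
\|w\|_{A(c/8,c/4)}^{1-\vartheta}.
\]
Here $\vartheta$ is independent of $h$, since $hx\to0$ and we may apply
\eqref{small} to fixed sets. By Young's inequality the last factor is absorbed
on the left, at the cost of a term $C_hC_0^s\|w\|_\omega$. Thus, for all
$s\ge0$,
\[
\|w\|_{A(qRh,Rh)}\le C_h\big(R_2^{-s}\|g\|+(C_0/h)^s\|\RR^*g\|\big).
\]
Now let $u=G_1F$, and let $\chi\in C_c^\infty(B_{Rh})$ equal $1$ near
$\overline B_{qRh}$. Then
\[
\langle\RR F,g\rangle
=\int\CC_1\nabla w:\nabla(\chi u)-\int\CC_1\nabla u:\nabla(\chi w),
\]
and only the terms containing $\nabla\chi$ survive. By interior estimates,
\begin{equation}\label{in}
|\langle\RR F,g\rangle|\le C_h\|G_1F\|_{B_{Rh}}
\big(R_2^{-s}\|g\|+(C_0/h)^s\|\RR^*g\|\big).
\end{equation}

\emph{Spectral splitting.} Put $Q=C_0R_2/h$. Write
$F=F_\infty+\sum_{k\ge0}F_k$, where $\RR F_\infty=0$ and $F_k$ is the spectral
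projection of $F$, for the operator $(\RR^*\RR)^{1/2}$, on the interval
$(\|\RR\|Q^{-k-1},\|\RR\|Q^{-k}]$. For $g=\RR F_k$ we have
\[
\langle\RR F,g\rangle=\|g\|^2,\qquad \|\RR^*g\|\le C_hQ^{-k}\|g\|,\qquad
\|F_k\|\le C_hQ^k\|g\|.
\]
So \eqref{in} with $s=k$ gives
\[
\|\RR F_k\|\le C_hR_2^{-k}\|G_1F\|_{B_{Rh}},\qquad
\|F_k\|\le C_h(C_0/h)^k\|G_1F\|_{B_{Rh}}.
\]
Then \eqref{out} with $s=(1+\eta)k$ gives
\[
\|G_2F_k\|_{B_{R'h}}\le C_h\big((R_1^{1+\eta}/R_2)^k
+(C_0^{2+\eta}h^\eta)^k\big)\|G_1F\|_{B_{Rh}},
\]
which is summable in $k$ when $h$ is small. Finally $G_2F_\infty=0$ in
$B_{R'h}$, by unique continuation.
\end{proof}

We now glue the continuations provided by $n+1$ balls.

\begin{proposition}\label{smallballs}
Let $E\subset\R^n$ be compact and $\eps>0$. For every sufficiently small $h$
there is $C_h$ such that
\[
|G_2F(hy)|+|(\nabla G_2F)(hy)|\le C_h\|G_1F\|_{B_{2\eps h}(hy)}
\qquad\text{for all }y\in E\text{ and all }F.
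\]
\end{proposition}

\begin{proof}
By compactness and interior estimates, it suffices to find, for each fixed $y$,
a number $\delta\in(0,\eps)$ such that, for all small $h$,
\[
\|G_2F\|_{B_{\delta h}(hy)}\le C_h\|G_1F\|_{B_{\eps h}(hy)}.
\]
By the uniform boundedness principle, this follows if for each
$g\in L^2(B_{\delta h}(hy))$ there is $\tilde g\in L^2(B_{\eps h}(hy))$ such
that $\int g\cdot G_2F=\int\tilde g\cdot G_1F$ for all $F$. Equivalently, we
need
\begin{equation}\label{goal}
G_1\tilde g=G_2g\quad\text{in }\omega .
\end{equation}

Choose coordinates in which $\nu$ is a positive multiple of
$\mathbf 1=(1,\dots,1)$. Take $l$ so large that the points $x_0=y+l\mathbf 1$
and $x_a=y+le_a$, $a=1,\dots,n$, have positive scalar product with $\nu$. For
small $\delta$ set
\[
B^0=hB_{\sqrt n\,l-3\delta}(x_0),\qquad B^a=hB_{l+2\delta}(x_a),\qquad
\mathcal Z=\Big(\bigcap_{a=1}^n\overline{B^a}\Big)\setminus B^0 .
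\]
If $h(y+z)\in\mathcal Z$, then $|z|^2-2lz_a\le Cl\delta$ for each $a$, while
$|z|^2-2l\,\mathbf 1\cdot z\ge-Cl\delta$. Hence $(n-1)|z|^2\le Cl\delta$. We
fix $\delta$ so small that $\mathcal Z\subset B_{\eps h/2}(hy)$, and then take
$h$ small.

Let $v=G_2g$. Since $B_\delta(y)\subset B_{l+\delta}(x_a)$, Lemma \ref{balls}
gives $|\int g\cdot G_2F|\le C\|G_1F\|_{B^a}$. By the Hahn--Banach theorem
there is $g_a\in L^2(B^a)$ such that $w_a=G_1g_a$ equals $v$ in $\omega$. By
unique continuation in connected sets, for $1\le a,b\le n$,
\[
w_a=w_b\ \text{ in }O\setminus(\overline{B^a}\cup\overline{B^b}),\qquad
w_a=v\ \text{ in }\W\setminus\overline{B^a}.
\]

Next, $L_2v=0$ in $hB_{\sqrt n\,l-\delta}(x_0)$. By Lemma \ref{runge}, $v$ is a
limit of functions $G_2F_k$ in $L^2(hB_{\sqrt n\,l-2\delta}(x_0))$. By Lemma
\ref{balls} with the indices interchanged, $G_1F_k$ converges in $L^2(B^0)$.
The limit $w_0$ solves $L_1w_0=0$ and equals $v$ in $B^0\cap\W$. The set
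$B^0\setminus\overline{B^a}$ is connected. It meets $\W$ for small $h$, because
it contains $h$ times the point
\[
x_0+\frac l2\,\frac{x_0-x_a}{|x_0-x_a|},
\]
which has positive scalar product with $\nu$. So $w_0=w_a$ in
$B^0\setminus\overline{B^a}$.

We conclude that the restriction of $w_1$ to
$\Omega_0\setminus\overline{B^1}$ extends to a solution $w$ of $L_1w=0$ in
$\Omega_0\setminus\mathcal Z$. Take $\chi\in C_c^\infty(B_{\eps h}(hy))$ equal
to $1$ near $\mathcal Z$. Then $\tilde g=-L_1((1-\chi)w)$ satisfies
\eqref{goal}.
\end{proof}

\subsubsection{A Carleman estimate for multipole expansions}

Let $H_j$ be the space of real harmonic polynomials in $z\in\R^n$ which are
homogeneous of degree $j$. We give it the Fischer product
$\langle p,q\rangle=p(\partial)q$. For $p\in H_j$ one has
\cite[Chapter 5]{ABR}
\begin{equation}\label{fischer}
|p|^2=n(n+2)\cdots(n+2j-2)\,\frac1{|\mathbb S^{n-1}|}
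\int_{\mathbb S^{n-1}}p^2 .
\end{equation}
Let $D_a=\partial/\partial z_a$, and let $Z_a:H_j\to H_{j+1}$ be its adjoint.
For $j\ge1$ put $\kappa_j=2/(2j+n-2)\le1/j$. Then
$Z_ap=z_ap-\frac12\kappa_j|z|^2D_ap$, and on $H_j$ we have
\begin{equation}\label{comm}
\sum_aZ_aD_a=j,\qquad D_aZ_b=\delta_{ab}+Z_bD_a-\kappa_jZ_aD_b .
\end{equation}
Let $\nu_j$ be the squared norm of $e\cdot D$ on $H_j$, where $e\in\R^n$ is a
unit vector. By \eqref{comm}, $\nu_{j+1}=1+(1-\kappa_j)\nu_j$. Since $\nu_1=1$,
we have $\nu_2=2-2/n\le n/2$, and by induction $\nu_j\le(j+n-2)/2$. Therefore
\begin{equation}\label{gap}
1-\kappa_j\nu_j\ge\frac{j}{2j+n-2}\ge\frac1n\qquad(j\ge2).
\end{equation}
All these operators act componentwise on $H_j^d=H_j\otimes\R^d$.

We fix the ball and the weight
\[
K=\overline B_{10}(-10e_n),\qquad \psi(y)=1+|y|^2+40y_n,
\]
and put $K_t=K\cap\{\psi\ge t\}$ for $t\ge0$. On $K$ we have
$\psi\le1-|y|^2$, so $K_t\subset\overline B_1$.

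Let $\tau\ge1$ and $\eps>0$. Let $\tau=\tau_1\ge\tau_2\ge\dots\ge0$ be a
sequence such that $\tau_j+\frac12\log j$ is nondecreasing. With
$\varphi=\psi-t-1/\tau$, define for $j\ge1$
\[
\rho_j=\eps j^{-1/2}e^{-\tau_j\varphi},\qquad
e^{\Phi_j}=(\rho_1\cdots\rho_{j-1})^{-1},\qquad
s_j=\tau_1+\dots+\tau_{j-1}.
\]
Thus $\Phi_1=0$ and $\nabla\Phi_j=s_j\nabla\psi$. Norms without a subscript are
taken in $L^2(dy)$.

\begin{lemma}[{\bf Carleman estimate}]\label{carleman}
There are $\eta_0\in(0,1)$ and $C$, depending only on $n$, such that the
following holds when $\eps\tau^2\le\eta_0$. Let $b_j(y)\in H_j^d$ be smooth and
supported in $K_t$, with $b_1=0$ and $b_j=0$ for large $j$. Put
$c_j=e^{\Phi_j}b_j$ and $N_j=\|\nabla c_j\|^2+s_j^2\|c_j\|^2$. Then
\[
\sum_{j\ge2}\big(j\tau\|c_j\|^2+\tau^{-1}N_j\big)\le
C\sum_{j\ge1}\big\|e^{\Phi_j}(2Z\cdot\nabla b_j+\Delta b_{j+1})\big\|^2 .
\]
\end{lemma}

\begin{proof}
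On $K_t$ we have $-1/\tau\le\varphi\le1$, and therefore
\[
\rho_{j+1}\le\rho_j,\qquad \sqrt j\,\rho_j\le3\eps,\qquad
|\nabla\log\rho_j|\le C\tau .
\]
Also $\tau\le s_j\le j\tau$ for $j\ge2$. Write
$\nabla_j^\pm=\nabla\pm\nabla\Phi_j$ and
$\Delta_j^\pm=\nabla_j^\pm\cdot\nabla_j^\pm$. Fix $j\ge2$. We omit the index
$j$ from $c,s,\rho,\Phi,\nabla^\pm,\Delta^\pm$, and denote the components of
$\nabla^\pm$ by $\partial_a^\pm$. The adjoint of $\partial_a^-$ is
$-\partial_a^+$, and $[\partial_a^+,\partial_b^-]=-4s\delta_{ab}$.

\emph{The first order term.} Integration by parts and \eqref{comm} give
\begin{equation}\label{pestov}
\|Z\cdot\nabla^-c\|^2-\|D\cdot\nabla^+c\|^2
=\int Q(\nabla^+c)+4s\sum_a\|Z_ac\|^2,
\end{equation}
where, for $w=(w_1,\dots,w_n)$ with $w_a\in H_j^d$,
\[
Q(w)=|w|^2-\kappa_j\sum_{a,b}\langle D_bw_a,D_aw_b\rangle .
\]
Since $\sum_{a,b}|D_bw_a|^2=j|w|^2$, we have $0\le Q(w)\le2|w|^2$. By
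Plancherel's theorem and \eqref{gap}, $\int Q(\nabla c)\ge\|\nabla c\|^2/n$.
As $Q$ is a nonnegative quadratic form, it follows that
\[
\|\nabla c\|^2\le2n\int Q(\nabla^+c)+Cs^2\|c\|^2 .
\]
Moreover $\sum_a|Z_ac|^2=(n+j-j\kappa_j)|c|^2\ge j|c|^2$. Using
$\tau\le s\le j\tau$ we obtain
\begin{equation}\label{gain}
j\tau\|c\|^2+\tau^{-1}N_j\le
C\big(\|Z\cdot\nabla^-c\|^2-\|D\cdot\nabla^+c\|^2\big).
\end{equation}

\emph{The second order term.} We have
\[
\|\rho\Delta^+c\|^2-\|\rho\Delta^-c\|^2
=4\int\rho^2\big\langle2\nabla\Phi\cdot\nabla c+c\,\Delta\Phi,\;
\Delta c+|\nabla\Phi|^2c\big\rangle .
\]
Integrate by parts, using Rellich's identity with the vector field
$\rho^2\nabla\Phi$, whose derivatives are bounded by $C\rho^2s\tau$. The
right-hand side is then at most $Cs\tau N_j\sup_{K_t}\rho^2$ in absolute value.
Since $\rho_{j-1}\ge\rho$,
\begin{equation}\label{second}
\|\rho_{j-1}\Delta^-c\|^2-\|\rho\Delta^+c\|^2\ge-C\eps^2\tau^2N_j .
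\end{equation}

\emph{The cross term.} Let $v=e^{\Phi_j}b_{j+1}=\rho c_{j+1}$. Then
\[
\nabla^-v=\rho\nabla_{j+1}^-c_{j+1},\quad
\Delta^-v=\rho\Delta_{j+1}^-c_{j+1},\quad
\nabla^+v=\rho\nabla_{j+1}^+c_{j+1}-2\tau_jv\nabla\psi .
\]
Since $[\Delta^+,\partial_a^-]=-8s\partial_a^+$, integration by parts gives
\begin{align*}
\int\langle Z\cdot\nabla^-c,\Delta^-v\rangle
&=-\int\langle\Delta^+c,D\cdot\nabla^+v\rangle
-8s\sum_a\int\langle\partial_a^+c,D_av\rangle\\
&=-\int\langle\rho\Delta^+c,D\cdot\nabla_{j+1}^+c_{j+1}\rangle+I,
\end{align*}
where
\[
I=-2\tau_j\sum_a\int\big\langle\partial_a^+c,
\partial_a^-(\nabla\psi\cdot Dv)\big\rangle
-8s\sum_a\int\langle\partial_a^+c,D_av\rangle .
\]
On $H_{j+1}$ each $D_a$ has norm at most $\sqrt{j+1}$, and
$\sqrt j\,\rho\le3\eps$. Hence $|I|\le C\eps\tau(N_j+N_{j+1})$.

\emph{Summation.} The $j$-th term on the right in the lemma is
$\|2Z\cdot\nabla^-c+\Delta^-v\|^2$. By the last computation, it is at least
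\begin{multline*}
4\|Z\cdot\nabla_j^-c_j\|^2-4\|D\cdot\nabla_{j+1}^+c_{j+1}\|^2\\
+\|\rho_j\Delta_{j+1}^-c_{j+1}\|^2-\|\rho_j\Delta_j^+c_j\|^2
-C\eps\tau(N_j+N_{j+1}).
\end{multline*}
This is also true for $j=1$, because $c_1=0$. Sum over $j\ge1$, group the terms
containing each $c_j$, and use \eqref{gain} and \eqref{second}. The errors add
up to at most $C\eta_0\tau^{-1}\sum N_j$, which is absorbed if $\eta_0$ is
small.
\end{proof}

\begin{proposition}\label{chain}
For every $C_*$ there is $r_*>0$, depending only on $n$ and $C_*$, with the
following property. Let $b_j\in C^\infty(B_2;H_j^d)$, $j\ge2$, vanish outside
$K$ and satisfy
\begin{gather}
|2Z\cdot\nabla b_j+\Delta b_{j+1}|\le
C_*\big(\sqrt j\,|b_j|+|b_{j+1}|+|\nabla b_{j+1}|\big),\label{rec}\\
\sup_j\sqrt{j!}\,r_*^{-j}\|b_j\|_{H^1(B_1)}<\infty .\label{type}
\end{gather}
Then every $b_j$ vanishes in $B_2\cap\{\psi>1/2\}$, which is a neighbourhood
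of $0$.
\end{proposition}

\begin{proof}
Put $\M(t,r)=\sup_{j\ge2}\sqrt{j!}\,r^{-j}\|b_j\|_{H^1(K_t)}$. Let
$\eps=\eta_0\tau^{-2}$, and suppose that $\M=\M(t,\eps/2)$ is finite. Let
$\chi=\chi_0(\tau(\psi-t))$, where $\chi_0$ is smooth, equal to $0$ on
$(-\infty,0]$ and to $1$ on $[1,\infty)$. Fix $j_*\ge2$ and choose
\[
\tau_j=\max\{0,\ \tau-\tfrac12\log^+(j/j_*)\}.
\]
Apply Lemma \ref{carleman} to the sequence $(\chi b_j)_{2\le j\le J}$, extended
by zero. We bound the norms on its right-hand side.
\begin{itemize}
\item For $j=1$ the norm is $\|\Delta(\chi b_2)\|\le C\tau^2$, where $C$ depends
on $b_2$.
\item For $j=J$ the norm tends to $0$ as $J\to\infty$, since the $s_j$ are
bounded and $\M<\infty$.
\item For $2\le j<J$ we use \eqref{rec}. Derivatives of $\chi$ occur only where
$\varphi\le0$, and there $e^{\Phi_j}\le\sqrt{j!}\,\eps^{-j}$. So the norm is at
most
\[
C(n,C_*)\big(\sqrt j\,\|c_j\|+\eps N_{j+1}^{1/2}
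+\tau^2\sqrt j\,2^{-j}\M\big).
\]
\end{itemize}
The first two terms of the last bound are absorbed when $\tau\ge\tau_*$, for
some $\tau_*=\tau_*(n,C_*)\ge40$. Letting $J\to\infty$, we obtain
$N_j^{1/2}\le C\tau^3(\M+1)$, with $C$ independent of $j,j_*,t$ and $\tau$.

For $j\le j_*$ we have $s_j=(j-1)\tau$, and $j_*$ is arbitrary. Hence, for all
$j\ge2$ and $\delta\ge1/\tau$,
\begin{equation}\label{step}
\|b_j\|_{H^1(K_{t+\delta})}\le C\tau^3(\M+1)
\frac{(\eps e^{1-\tau\delta})^{j-1}}{\sqrt{(j-1)!}} .
\end{equation}
Since $8e^{-4}<1$, the choice $\delta=5/\tau$ gives
\begin{equation}\label{iter}
\M(t+5/\tau,\eps/8)\le C\tau^5\big(\M(t,\eps/2)+1\big).
\end{equation}

Now set $r_*=\eta_0\tau_*^{-2}/2$ and
\[
\tau^{(k)}=2^k\tau_*,\qquad \eps^{(k)}=\eta_0(\tau^{(k)})^{-2},\qquad
t_0=0,\qquad t_{k+1}=t_k+5/\tau^{(k)} .
\]
Then $t_k\le1/4$. By \eqref{type} and \eqref{iter},
$\M(t_k,\eps^{(k)}/2)\le e^{C(k+1)^2}$. Therefore \eqref{step} with
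$\delta=1/4$ yields
\[
\|b_j\|_{H^1(K_{1/2})}\le\exp\big(C(k+1)^2-2^{k-2}\tau_*\big)\qquad(j\ge2).
\]
The right-hand side tends to $0$ as $k\to\infty$.
\end{proof}

\subsubsection{Transfers of short range are differential operators}

\begin{proposition}\label{local}
There is $\eps_0=\eps_0(n,m)\in(0,1/2)$ with the following property. Let $\PP$
and $\PP'$ be Laplace systems of size $m$ whose coefficients have norm at most
$\eps_0$ in $C^2(B_6)$. Let $\T$ be a linear map from solutions of $\PP V=0$ in
$B_5$ to solutions of $\PP'V'=0$ in $B_2$. Suppose that, for some constant $C$,
\begin{equation}\label{range}
|\T V(y)|\le C\|V\|_{B_{\eps_0}(y)}\qquad\text{for all }V
\text{ and all }y\in B_2 .
\end{equation}
If the implication
\begin{equation}\label{first}
V(y)=0,\quad\nabla V(y)=0\quad\Longrightarrow\quad\T V(y)=0
\end{equation}
holds for every $y\in B_2\setminus K$, then it holds for every $y$ in a
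neighbourhood of $0$.
\end{proposition}

\begin{proof}
Multiply the coefficients of $\PP$ by a fixed function in $C_c^\infty(B_6)$
equal to $1$ on $B_5$. For $y\in B_2$ let $\PP_y$ be the resulting operator
written in the variable $z=x-y$. For small $\eps_0$, Lemma \ref{log} provides
inverses $\G_{y,s}:Y^{s-2}\to X^s$, which depend smoothly on $y$.

\emph{Step 1: a basis of solutions centred at $y$.} Let $j\ge0$ and
$s=j+\frac12$. For $p\in H_j^m$ write $|p|_{\mathbb S}$ for the $L^2$ norm on
the unit sphere, and set
\[
U_yp=p-\G_{y,s}\PP_yp,\qquad V_y^p(x)=(U_yp)(x-y).
\]
Since $\Delta p=0$ and the coefficients are supported in $\{|z|\le8\}$, we have
$[\PP_yp]_{s-2}\le C\eps_0(j+1)|p|_{\mathbb S}$. So
\begin{equation}\label{corr}
(j+1)[U_yp-p]_s+[\nabla(U_yp-p)]_{s-1}\le C\eps_0(j+1)|p|_{\mathbb S}.
\end{equation}
Here and in Steps 2 and 3, $C$ depends only on $n$ and $m$. The function $U_yp$
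belongs to $H^1_{loc}(\R^n)$, so its singularity at $0$ is removable. It is a
smooth solution on $\R^n$, equal to $p+O(|z|^{j+1})$ at $0$.

Let $\V_j$ be the space of solutions of $\PP V=0$ on $\R^n$ for which
$|x|^{-s-n/2}V$ is square integrable at infinity. It does not depend on $y$,
and it contains $V_y^p$. If $V\in\V_j$ is $O(|x-y|^{j+1})$, then
$V(y+\cdot)\in X^s$, and so $V=0$. Also, the first nonzero Taylor term of any
solution is harmonic. By successive subtraction, every $V\in\V_j$ has a unique
expansion
\begin{equation}\label{exp}
V=\sum_{i\le j}V_y^{p_i(y)},\qquad p_i(y)\in H_i^m .
\end{equation}
In particular $\V_j$ is finite dimensional, and the $p_i$ are smooth in $y$.

\emph{Step 2: moving the centre.} We claim that
\begin{equation}\label{conn}
\partial_{y_a}V_y^p=-V_y^{D_ap}+V_y^{\Theta_a^jp},\qquad
\|\Theta_a^j\|+\|\nabla_y\Theta_a^j\|\le C,
\end{equation}
for linear maps $\Theta_a^j(y)$ of $H_j^m$ into itself.

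Let $g=(\partial_{y_a}\PP_y)U_yp$. Differentiate $\PP_yU_yp=0$ with respect to
$y_a$ and with respect to $z_a$. We find that $\PP_y$ maps both
\[
\partial_{y_a}U_yp\in X^s\qquad\text{and}\qquad
\partial_{z_a}U_yp-U_yD_ap\in X^{s-1}
\]
to $-g$. Hence, as a function of $z$,
\[
\partial_{y_a}V_y^p+V_y^{D_ap}=\G_{y,s-1}g-\G_{y,s}g .
\]
The left side belongs to $\V_j$ and is $O(|z|^j)$. So it equals
$U_y\Theta_a^jp$ for a unique $\Theta_a^jp\in H_j^m$.

To estimate $\Theta_a^j$, let $\|V\|_*$ be the $L^2$ norm of $|z|^{-j}V$ on
$\{1<|z|<2\}$. It is at most $C[V]_s$ and at most $C[V]_{s-1}$. By
\eqref{corr} and the support of $g$,
\[
[g]_{s-2}+[g]_{s-3}\le C(j+1)|p|_{\mathbb S}.
\]
So \eqref{logest} gives $\|U_y\Theta_a^jp\|_*\le C|p|_{\mathbb S}$. On the
other hand, for small $\eps_0$, \eqref{corr} gives
$|q|_{\mathbb S}\le C\|U_yq\|_*$ for all $q\in H_j^m$. This bounds
$\Theta_a^j$.

Now differentiate $U_y\Theta_a^jp=(\G_{y,s-1}-\G_{y,s})g$ in $y$, with $z$
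fixed, and use $\partial_y\G=-\G(\partial_y\PP_y)\G$. By \eqref{logest}, the
operators $(\partial_y\PP_y)\G$ are bounded on the spaces $Y$ uniformly in the
index. So the same argument bounds $\nabla_y\Theta_a^j$. By \eqref{fischer},
operator norms on $H_j^m$ are the same for $|\cdot|_{\mathbb S}$ and for the
Fischer norm. This proves \eqref{conn}.

\emph{Step 3: the equations for the multipoles.} Define linear maps
$\ell_j(y):H_j^m\to\R^m$ by
\[
\ell_j(y)p=(\T V_y^p)(y).
\]
They are smooth in $y$, since $\V_j$ is finite dimensional. For $V$ as in
\eqref{exp} we have $\T V(y)=\sum_i\ell_i(y)p_i(y)$. Differentiating
\eqref{exp} gives $\partial_ap_i=D_ap_{i+1}-\Theta_a^ip_i$. Thus
\begin{equation}\label{cov}
\partial_a\T V=\sum_i(\mathcal D_a\ell)_i\,p_i,\qquad
(\mathcal D_a\ell)_i=\partial_a\ell_i+\ell_{i-1}D_a-\ell_i\Theta_a^i ,
\end{equation}
with $\ell_{-1}=0$. At a given point the values $p_i$ are arbitrary, and
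$\PP'\T V=0$. Therefore
\[
\sum_a\big(\mathcal D_a\mathcal D_a\ell+M_a'\mathcal D_a\ell\big)+M_0'\ell=0,
\]
where $M_a'$ are the coefficients of $\PP'$.

Take the component of degree $j+1$. The term $\ell_{j-1}\sum_aD_aD_a$ vanishes,
because our polynomials are harmonic. What remains is
\[
\Delta\ell_{j+1}+2\sum_a(\partial_a\ell_j)D_a
=O\big(\sqrt{j+1}\,|\ell_j|+|\ell_{j+1}|+|\nabla\ell_{j+1}|\big).
\]
Represent $\ell_j$, through the Fischer product, by $b_j\in H_j^{m^2}$. Then
$\ell_jD_a$ is represented by $Z_ab_j$. We obtain \eqref{rec} with
$C_*=C_*(n,m)$.

\emph{Step 4: conclusion.} By \eqref{first}, the $b_j$ with $j\ge2$ vanish
outside $K$. By \eqref{corr} and \eqref{fischer},
\[
\|V_y^p\|_{B_{2\eps_0}(y)}\le C(2\eps_0)^j|p|/\sqrt{j!}.
\]
For $y\in B_1$, \eqref{range} and interior estimates give the same bound for
$\T V_y^p$ and its gradient at $y$, with a constant independent of $j$ and $y$.
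By \eqref{cov}, condition \eqref{type} holds as soon as $3\eps_0\le r_*$.

Proposition \ref{chain} now shows that $\ell_j(y)=0$ for all $j\ge2$ and all
$y\in B_1\cap\{\psi>1/2\}$. At such a point, $\T V(y)$ is a fixed linear
function of $V(y)$ and $\nabla V(y)$, for every $V\in\bigcup_j\V_j$.

Finally let $V$ be any solution in $B_5$. Take $\chi\in C_c^\infty(B_3(y))$
equal to $1$ on $B_2(y)$, and put $W_j=\G_{y,j+1/2}\PP(\chi V)$. Then
$\chi V-W_j\in\V_j$, and \eqref{logest} gives $\|W_j\|_{B_1(y)}\le C2^{-j}$. So
$\chi V-W_j\to V$ in $L^2(B_1(y))$, and hence in $C^1$ near $y$. By
\eqref{range} the linear relation passes to the limit. This proves
\eqref{first}.
\end{proof}

\subsubsection{Identification of the Lam\'e parameters}

\begin{proof}[Proof of Theorem \ref{ucp}]
Let $\W'$ be the connected component of the interior of
$\{x\in\mathcal U:\CC_1(x)=\CC_2(x)\}$ which contains the given ball. By Lemma
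\ref{match}(c) the tensors are matched on $\W'$. Suppose that
$\W'\ne\mathcal U$. Then there is a ball $\W\subset\W'$ touching
$\partial\W'$, whose double has closure in $\mathcal U$. Put the origin at a
point of contact, with $\nu=-e_n$. We are in the setting of Section
\ref{transfer}. We shall reach a contradiction by proving that $\CC_1=\CC_2$
near $0$.

\emph{Step 1: the transfer.} Let $\iota$ be the inversion in the sphere
$\partial K$. It fixes $0$ and maps the exterior of $K$ into the interior. For
$r\le6$ the set $E_r=h\,\iota(B_r)$ is a ball containing $0$. For small $h$ the
interior of $hK$ lies in $\W$. Let $\eps_0$ be given by Proposition
\ref{local} with $m=n+1$. Choose $\eps$ such that
$B_{3\eps}(\iota(y))\subset\iota(B_{\eps_0}(y))$ for all $y\in\overline B_2$.
Then take $h$ small.

Let $L_1u=0$ in $E_5$. By Lemma \ref{runge}, $u$ is a limit of functions
$G_1F_k$ in $L^2(E_4)$. By Proposition \ref{smallballs}, the functions $G_2F_k$
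converge in $C^1(E_2)$, and the limit $Tu$ depends only on $u$. It satisfies
\begin{equation}\label{T}
L_2Tu=0\ \text{ in }E_2,\qquad Tu=u\ \text{ in }E_2\cap\W,
\end{equation}
and $|Tu(x)|+|\nabla Tu(x)|\le C\|u\|_{B_{2\eps h}(x)}$ for $x\in E_2$.

\emph{Step 2: the transfer is differential.} Consider the map
\[
V=(w,f)\longmapsto(Tu,\dv Tu),\qquad u=w+\nabla f .
\]
By Lemma \ref{red} it takes solutions of $\PP_1^\sharp$ in $E_5$ to solutions
of $\PP_2^\flat$ in $E_2$. Apply on both sides the Kelvin transform
\[
V\longmapsto|y+10e_n|^{2-n}V(h\,\iota(y)).
\]
It preserves orders of vanishing. It turns our two systems into Laplace systems
whose coefficients are $O(h)$ in $C^2(B_6)$. The resulting map $\T$ satisfies
\eqref{range}, by Step 1 and interior estimates.

If $V$ and $\nabla V$ vanish at a point, so does $\Delta V$, and hence so do
$u$ and $\dv u$. Thus \eqref{T} gives \eqref{first} on $B_2\setminus K$. By
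Proposition \ref{local} there is a ball $B\subset E_2$ centred at $0$ such
that, for $x\in B$,
\begin{equation}\label{first2}
V(x)=0,\quad\nabla V(x)=0\quad\Longrightarrow\quad
Tu(x)=0,\quad\dv Tu(x)=0 .
\end{equation}

\emph{Step 3: the transfer is the identity.} We need a standard fact. For small
$h$ and $x\in E_2$, every $2$-jet at $x$ which is annihilated by $L_1$ at $x$
is the jet of a solution in $E_6$. Indeed, after rescaling by $h$ the operator
tends to its principal part frozen at $0$. Solve the Dirichlet problem in $E_6$
with data in the space of polynomial solutions, of degree at most two, of the
limit operator. For small $h$, taking the $2$-jet at $x$ of the solution is
injective on this space. By counting dimensions, it is onto the annihilated
jets. The same applies to the scalar operator on the left of \eqref{feq}.

From now on $u$ denotes a solution of $L_1u=0$ in $E_6$, and $x\in B$. Suppose
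that $u(x)=0$ and that $\nabla u(x)$ is symmetric with zero trace. Solve
\eqref{feq} in $E_5$, with the parameters of $\CC_1$. By adding a solution of
the homogeneous equation, we can arrange that
\[
f(x)=0,\qquad\nabla f(x)=0,\qquad\nabla^2f(x)=\nabla u(x),
\]
because this jet satisfies \eqref{feq} at $x$. By Lemma \ref{red}(c) we may
apply \eqref{first2} to $V=(u-\nabla f,f)$. We get $Tu(x)=0$ and
$\dv Tu(x)=0$.

Infinitesimal rigid motions solve both systems. So $T$ fixes them, by \eqref{T}
and unique continuation. Subtracting such a motion from $u$, we conclude that
\begin{equation}\label{divzero}
\dv u(x)=0\quad\Longrightarrow\quad(Tu-u)(x)=0,\quad\dv(Tu-u)(x)=0 .
\end{equation}
The first conclusion means that $Tu-u=\beta\dv u$ in $B$, for a vector field
$\beta$ independent of $u$. This field is smooth, since at each point some
solution has nonzero divergence. The second conclusion then says that
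$\beta(x)\cdot\nabla\dv u(x)=0$ whenever $\dv u(x)=0$.

Let $e,e'$ be orthonormal vectors. In the variable $z$ centred at $x$, the jet
\[
\frac12\Big((e\cdot z)^2
-\frac{\lambda_1(x)+2\mu_1(x)}{\mu_1(x)}(e'\cdot z)^2\Big)e
\]
is annihilated by $L_1$ at $x$ and has divergence $e\cdot z$. Hence
$\beta(x)\cdot e=0$ for every $e$. So $Tu=u$ in $B$.

\emph{Step 4: the parameters agree.} We have shown that every $2$-jet
annihilated by $L_1$ at $x\in B$ is also annihilated by $L_2$. So
$L_2=A(x)L_1$ in $B$, for some matrix $A(x)$. Testing on $(e'\cdot z)^2e$ gives
$A=\gamma I$ with $\gamma=\mu_2/\mu_1$. Testing on $(e\cdot z)^2e$ gives
$\lambda_2=\gamma\lambda_1$. Hence $\CC_2=\gamma\CC_1$, and
\[
0=L_2v-\gamma L_1v=(\CC_1\nabla v)\nabla\gamma\qquad\text{for every smooth }v.
\]
The choice $v(x)=x$ yields $(n\lambda_1+2\mu_1)\nabla\gamma=0$. So $\gamma$ is
constant in $B$. It equals $1$ in $B\cap\W$. Thus $\CC_1=\CC_2$ in $B$, which
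contradicts $0\in\partial\W'$.
\end{proof}

\begin{thebibliography}{99}\small

\bibitem{ADMR} G. Alessandrini, M. Di Cristo, A. Morassi and E. Rosset, Stable
determination of an inclusion in an elastic body by boundary measurements,
\emph{SIAM J. Math. Anal.} 46 (2014), 2692--2729.

\bibitem{AM} G. Alessandrini and A. Morassi, Strong unique continuation for the
Lam\'e system of elasticity, \emph{Comm. Partial Differential Equations} 26
(2001), 1787--1810.

\bibitem{AV} G. Alessandrini and S. Vessella, Lipschitz stability for the
inverse conductivity problem, \emph{Adv. in Appl. Math.} 35 (2005), 207--241.

\bibitem{AITY} D. D. Ang, M. Ikehata, D. D. Trong and M. Yamamoto, Unique
continuation for a stationary isotropic Lam\'e system with variable
coefficients, \emph{Comm. Partial Differential Equations} 23 (1998), 371--385.

\bibitem{ABR} S. Axler, P. Bourdon and W. Ramey, \emph{Harmonic Function
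Theory}, 2nd ed., Springer, 2001.

\bibitem{BFMRV} E. Beretta, E. Francini, A. Morassi, E. Rosset and S. Vessella,
Lipschitz continuous dependence of piecewise constant Lam\'e coefficients from
boundary data: the case of non-flat interfaces, \emph{Inverse Problems} 30
(2014), 125005.

\bibitem{BFV} E. Beretta, E. Francini and S. Vessella, Uniqueness and Lipschitz
stability for the identification of Lam\'e parameters from boundary
measurements, \emph{Inverse Probl. Imaging} 8 (2014), 611--644.

\bibitem{C} A. P. Calder\'on, On an inverse boundary value problem, in
\emph{Seminar on Numerical Analysis and its Applications to Continuum Physics},
Soc. Brasil. Mat., Rio de Janeiro, 1980, 65--73.

\bibitem{CHN} C. I. C\^arstea, N. Honda and G. Nakamura, Uniqueness in the
inverse boundary value problem for piecewise homogeneous anisotropic
elasticity, \emph{SIAM J. Math. Anal.} 50 (2018), 3291--3302.

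\bibitem{CLLT} C. I. C\^arstea, T. Liimatainen, Y.-H. Lin and W. Trad, The
conformal Poisson embedding method for the anisotropic Calder\'on problem with
a potential, arXiv:2610.13592.

\bibitem{CO} C. I. C\^arstea and L. Oksanen, Formal proof of an anisotropic
Calder\'on uniqueness theorem, arXiv:2611.10537.

\bibitem{ER} G. Eskin and J. Ralston, On the inverse boundary value problem for
linear isotropic elasticity, \emph{Inverse Problems} 18 (2002), 907--921.

\bibitem{FMRS} S. Foschiatti, A. Morassi, E. Rosset and E. Sincich,
Identification of an inclusion from local Cauchy data for time-harmonic elastic
waves, arXiv:2606.16381.

\bibitem{GS} R. Gaburro and E. Sincich, Lipschitz stability for the inverse
conductivity problem for a conformal class of anisotropic conductivities,
\emph{Inverse Problems} 31 (2015), 015008.

\bibitem{Ik} M. Ikehata, Inversion formulas for the linearized problem for an
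inverse boundary value problem in elastic prospection, \emph{SIAM J. Appl.
Math.} 50 (1990), 1635--1644.

\bibitem{IUY} O. Yu. Imanuvilov, G. Uhlmann and M. Yamamoto, On uniqueness of
Lam\'e coefficients from partial Cauchy data in three dimensions,
\emph{Inverse Problems} 28 (2012), 125002.

\bibitem{IY} O. Yu. Imanuvilov and M. Yamamoto, Global uniqueness in inverse
boundary value problems for the Navier--Stokes equations and Lam\'e system in
two dimensions, \emph{Inverse Problems} 31 (2015), 035004.

\bibitem{Is} V. Isakov, On uniqueness of recovery of a discontinuous
conductivity coefficient, \emph{Comm. Pure Appl. Math.} 41 (1988), 865--877.

\bibitem{KV} R. Kohn and M. Vogelius, Determining conductivity by boundary
measurements, \emph{Comm. Pure Appl. Math.} 37 (1984), 289--298.

\bibitem{NU1} G. Nakamura and G. Uhlmann, Global uniqueness for an inverse
boundary problem arising in elasticity, \emph{Invent. Math.} 118 (1994),
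457--474; erratum, 152 (2003), 205--207.

\bibitem{NU2} G. Nakamura and G. Uhlmann, Inverse problems at the boundary for
an elastic medium, \emph{SIAM J. Math. Anal.} 26 (1995), 263--279.

\bibitem{O1} OpenAI, Smooth anisotropic uniqueness in the Calder\'on problem
from one boundary patch, preprint, 24 September 2026, github.com/openai/math.

\bibitem{O2} OpenAI, Global uniqueness for the smooth isotropic elasticity
inverse problem, preprint, 24 September 2026, github.com/openai/math.

\bibitem{MR} A. Morassi and E. Rosset, Stable determination of an inclusion in
an inhomogeneous elastic body by boundary measurements, arXiv:1610.01541.

\bibitem{PSU} G. P. Paternain, M. Salo and G. Uhlmann, Invariant distributions,
Beurling transforms and tensor tomography in higher dimensions, \emph{Math.
Ann.} 363 (2015), 305--362.

\bibitem{UW} G. Uhlmann and Y. Wang, The partial data Calder\'on problem in
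dimension three, arXiv:2606.10247.

\bibitem{Z} V. P. Zahariuta, Separately analytic functions, generalizations of
Hartogs' theorem, and envelopes of holomorphy, \emph{Math. USSR-Sb.} 30 (1976),
51--67.

\end{thebibliography}
\end{document}
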